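\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\numberwithin{equation}{section}

\title{The Beilinson--Bloch conjecture in analytic rank at most one for the mirror quintic over quadratic function fields}
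\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an analogue of the theorem of Gross--Zagier and Kolyvagin for the mirror quintic threefold over $\F_q(t)$, with $q\equiv 1 \bmod 10$. Over any quadratic extension unramified at the three bad places, the Beilinson--Bloch conjecture holds if the analytic rank is at most one. It follows that the conjecture holds for $100\%$ of such extensions of a given genus as $q$ grows, and that for half of them the homologically trivial Chow group has rank one. The results extend to hypergeometric motives of every odd weight at least three. The cycles are Frobenius traces on a motivic spinor module, which we build from the matrix square roots of a polynomial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Beilinson \cite{Bei} and Bloch \cite{Blo} conjectured that every smooth projective variety $X$ over a global field $L$ satisfies
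\begin{gather}\label{eqBB}
\dim_\Q \CH^i(X)_0=\ord_{s=i}L(H^{2i-1}(X_{\ol L},\Q_\ell),s),
\end{gather}
where $\CH^i(X)_0$ consists of the rational cycle classes of codimension $i$ that are homologically trivial. The case $i=1$ is the rank conjecture of Birch and Swinnerton-Dyer. There the basic result is the theorem of Gross--Zagier and Kolyvagin on elliptic curves of analytic rank at most one; see \cite{Qiu} for function fields. In higher codimension there are deep results on Selmer groups \cite{LTXZZ} and on the nonvanishing of Chow groups \cite{LL}. They give no upper bound for a Chow group, since they do not control the kernel of the Abel--Jacobi map.

Over a function field one can spread $X$ out and study cycles on the total space. In this way Broe \cite{Bro} proved \eqref{eqBB} for some non-isotrivial varieties, including the generic fiber of any Lefschetz pencil on a cubic fourfold over $\F_q$. His main examples have two special features. The total space is a blowup of a variety whose cycles are already understood, a property that is lost under finite extension of the base. Moreover, the middle Chow group of a cubic threefold or fivefold is rationally the Mordell--Weil group of an abelian variety. We prove the analogue of the Gross--Zagier--Kolyvagin theorem for a class of varieties with neither feature.

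Let $n\ge5$ be odd, let $q\equiv1 \bmod 2n$, and put $K=\F_q(t)$. Consider the hypersurface
\begin{gather}\label{eqMirror}
x_1+\dots+x_{n-1}+\frac{1}{t\,x_1\cdots x_{n-1}}=n
\end{gather}
in the torus $\Gm^{n-1}$ over $K$. Let $X$ be its closure in a projective toric variety whose fan refines the normal fan of the Newton polytope, chosen so that $X$ is smooth. We call $X$ a \textbf{mirror Dwork variety}. For $n=5$ one may take the mirror quintic threefold \cite{Bat}. The places of bad reduction are $t=0,1,\infty$.

\begin{thm}[Theorem \ref{thmBB} and proposition \ref{propMirror}]\label{thmIntro}
Let $L/K$ be a quadratic extension which is unramified at $0$, $1$ and $\infty$. Let $\nu$ be the order of vanishing at $s=(n-1)/2$ of the $L$-function of the middle cohomology of $X_L$. If $\nu\le1$, then the Beilinson--Bloch conjecture holds for $X_L$ in every codimension. For arbitrary $\nu$, it holds as soon as the height pairing on $\CH^{(n-1)/2}(X_L)_0$ has rank at least $\nu-1$.
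\end{thm}

These extensions are the fields $K(\sqrt g)$ with $g$ squarefree of even degree and $g(0)g(1)\ne0$. The hypothesis $\nu\le 1$ is almost always satisfied.

\begin{cor}[Subsection \ref{ssecDensity}]\label{corIntro}
Fix an even integer $m\ge2$, and let $q$ tend to infinity through the powers of a fixed $q_0\equiv 1\bmod 2n$. Among the polynomials $g$ of degree $m$ as above, the proportion for which the Beilinson--Bloch conjecture holds for $X_{K(\sqrt g)}$ tends to $1$. The proportions for which $\CH^{(n-1)/2}(X_{K(\sqrt g)})_0$ has dimension zero and one both tend to $1/2$.
\end{cor}

In rank one the generator has infinite order in the Griffiths group (remark \ref{remGriff}), so these cycles are not accounted for by any abelian variety. We do not treat extensions ramified at a bad place, and for $\nu\ge2$ we do not construct the first $\nu-1$ cycles.

The proof has two halves. For the upper bound, we show that the relevant motive $H_g$ over $\F_q$ is finite-dimensional (theorem \ref{thmFd}). Frobenius then controls its Chow groups, as in the work of Soul\'e and Kahn \cite{Kah}. Our argument is a noncommutative form of Deligne's study of symmetric powers of a curve with a rank one sheaf \cite[Appendix]{BE}, in the spirit of Godement--Jacquet \cite{GJ}. It is combined with a computation of correspondences in a family, an idea used by Voisin \cite{Voi}.

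For the lower bound we must construct a cycle. We show that a variety of matrices $J$ with $J^2=tg(t)$ has a motive on which $H_g$ acts by Clifford multiplication, and that its Euler characteristic is, up to sign, exactly the dimension of the spin representation (theorem \ref{thmSpin}). A parity argument then produces a nonzero trace, which is the desired cycle. No height has to be computed.

Several ingredients of the second half come from the geometric Langlands program. Hypergeometric sheaves were realized as Hecke eigenvalues by Kamgarpour--Yi \cite{KY}, following Heinloth--Ng\^o--Yun \cite{HNY}, and section \ref{secHecke} is a concrete form of their work. Our variety of square roots geometrizes the period of Guo and Jacquet \cite{Guo}; for rank two see Lysenko \cite{Lys}. That spinors should occur in such periods is part of the picture of Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV}. Clifford operators on periods, and their relation through Frobenius traces to special cycles such as those of Yun--Zhang \cite{YZ}, appear in the work of Liu and Wang (\cite{LW}, \cite{Wan}).

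\subsection*{Structure of the paper}
Section \ref{secPrelim} contains generalities on motives. Section \ref{secHyp} introduces hypergeometric motives and proves finite-dimensionality. Section \ref{secHecke} relates them to Hecke modifications, and section \ref{secSpin} constructs the spinor module. Section \ref{secBB} proves the Beilinson--Bloch conjecture for hypergeometric motives and deduces the two statements above.

\subsection*{Notation and conventions}
We fix $k=\F_q$ of odd characteristic, $K=k(t)$, a prime $\ell\nmid q$, and an isomorphism of $E=\ol\Q_\ell$ with $\mathbb C$. We write $\DM(Y)$ for constructible Beilinson motives on $Y$ with coefficients in $E$, and $\one$ for the unit. We use the six functors and the $\ell$-adic realization (\cite{CD1}, \cite{CD2}), the K\"unneth formulas \cite{JY}, and the fact that a motive with vanishing stalks is zero. The two direct images to the base field are $R\Gamma_c$ and $R\Gamma$. Morphisms satisfy Galois descent from $\ol k$ to $k$.

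We also use the weight structure of \cite{Bon}. The functors $f^*$ and $f_!$ preserve weights $\le0$, and $f_*$ preserves weights $\ge0$. If $A$ has weights $\le0$ and $B$ has weights $\ge0$, then $\Hom(A,B[1])=0$. Over a field the objects $M$ of weight zero are the Chow motives, and $\CH^j(M)=\Hom(\one,M(j)[2j])$.

A \textbf{character} is a character of $k^\times$; over $\ol k$ we allow any tame character of finite order. For a character $\alpha$ and a unit $u$ on $Y$, we denote by $\alpha(u)\in\DM(Y)$ the corresponding rank one summand of a Kummer cover. The quadratic character is $\phi$. Finally, $T=\Gm$ has coordinate $t$, and $T^\circ=T-\{1\}$.

\section{Preliminaries on motives}\label{secPrelim}

\subsection{A vanishing criterion}
\begin{lem}\label{lemTorus}
Let $a:\Gm\times Y\to Y$ be an action, and let $\mc F\in\DM(Y)$ satisfy $a^*\mc F\cong\alpha\boxtimes\mc F$ with $\alpha\neq1$. Then $R\Gamma_c(Y,\mc F)=0$. If $\iota:Y\to Y'$ is an equivariant immersion, then $\iota_*\mc F$ vanishes on the fixed locus of $Y'$.
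\end{lem}
\begin{proof}
We have $R\Gamma_c(\Gm,\alpha)=0$, while $\one[-1]$ is a summand of $R\Gamma_c(\Gm)$. Applying $R\Gamma_c$ to the hypothesis gives the first claim. By smooth base change, $\iota_*\mc F$ satisfies the same hypothesis. Restrict it to the fixed locus and push forward along $\Gm$ to get the second.
\end{proof}
In particular, if $j$ is the inclusion of the complement of a normal crossings divisor, then $j_*$ of a Kummer motive vanishes along each component around which the monodromy is nontrivial.

\subsection{Finite-dimensional motives and Frobenius}\label{ssecFrob}
Call $N\in\DM(k)$ \textbf{even} if its realization is a vector space in degree zero, say of dimension $d$, and $\bigwedge^{d+1}N=0$. This can be checked over $\ol k$. Every endomorphism $u$ of an even motive satisfies the characteristic polynomial of its realization. Indeed, this Cayley--Hamilton identity is the partial trace of $u^{\otimes d}\otimes 1$ composed with the antisymmetrizer. Applying it to idempotents, we see that a summand of an even motive is zero if its realization is zero.

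Frobenius defines a tensor automorphism $F$ of the identity functor of $\DM(k)$, which realizes to the geometric Frobenius. Call $N$ \textbf{$F$-finite} if some nonzero polynomial in $F$ kills $N$. These objects form a thick subcategory which is stable under duals and contains the even motives. They have a functorial decomposition $N=\bigoplus_\lambda N_\lambda$, with $F-\lambda$ nilpotent on $N_\lambda$. The \textbf{eigenvalues} of $N$ are the $\lambda$ with $N_\lambda\ne0$. We have $(N^\vee)_\lambda=(N_{1/\lambda})^\vee$, and by naturality of $F$,
\begin{gather}\label{eqEigen}
\Hom(\one,N(j)[i])=\Hom(\one,N_{q^j}(j)[i]).
\end{gather}

\section{Hypergeometric motives}\label{secHyp}

\subsection{Definition and endomorphisms}
Fix $r\ge2$ and characters $\beta$ and $\alpha_i$, for $i\in\Z/r$, with $\alpha_i\beta\ne1$ for all $i$. Let $U=(\A^1-\{0,1\})^r$, with coordinates $a_i$, and put $u_i=a_i/(a_i-1)$. Define
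\begin{gather*}
f=u_1\cdots u_r:U\to T,\qquad \Psi=\bigotimes_i\alpha_i(a_i)\otimes\beta(1-a_i),\qquad \mc H=f_!\Psi .
\end{gather*}
The $i$-th factor of $\Psi$ has monodromy $\alpha_i$, $(\alpha_i\beta)^{-1}$, $\beta$ at $u_i=0,1,\infty$. For a $T$-scheme $S$ we write $U_S=U\times_TS$.

\begin{prop}[{\cite[Theorem 8.4.2]{Ka1}}]\label{propKatz}
The realization of $\mc H$ is a single sheaf $\rho$ in degree $r-1$. It is the direct image of its restriction to $T^\circ$, which is lisse of rank $r$, tame, geometrically irreducible, and pure of weight $r-1$. The local monodromy has characters $\alpha_i$ at $0$, is a pseudoreflection at $1$, and is $\beta$ times a single unipotent Jordan block at $\infty$.
\end{prop}
It follows that $\rho$ stays geometrically irreducible on every finite cover, being both semisimple and indecomposable there.

\begin{lem}\label{lemClean}
The map $f_!\Psi\to f_*\Psi$ is an isomorphism. In particular, $\mc H$ has weight zero.
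\end{lem}
\begin{proof}
Let $\iota=(u_1,\dots,u_r,f):U\to(\PP^1)^r\times T$. We must show that $\iota_*\Psi$ vanishes at the boundary of the image. Where all $u_i$ lie in $\Gm$, the boundary is the union of the divisors $u_i=1$, and these have nontrivial monodromy.

At any other boundary point there are $i,j$ with $u_i=0$ and $u_j=\infty$. Near such a point we may ignore the conditions $u_i,u_j\ne1$ and remove from $\Psi$ a factor which is invertible there. The $i$-th and $j$-th factors then become $\alpha_i(u_i)\otimes\beta(u_j^{-1})$. The action $(u_i,u_j)\mapsto(\lambda u_i,\lambda^{-1}u_j)$ preserves $f$, fixes the point, and has character $\alpha_i\beta\ne1$. Lemma \ref{lemTorus} applies.
\end{proof}

Let $\pi:T^n\to T^{(n)}$ be the quotient by the symmetric group $S_n$.

\begin{lem}\label{lemEnd}
Over $\ol k$, the algebra $\End(\pi_*\mc H^{\boxtimes n})$ is spanned by the permutations.
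\end{lem}
\begin{proof}
Put $\mc K=\mc H^{\boxtimes n}$. We first show that $\End(\mc K)=E$. By lemma \ref{lemClean}, the K\"unneth formulas and duality,
\begin{gather*}
\End(\mc K)=\Hom(Q^{\otimes n},\one(-rn)[-2rn]),\qquad Q=R\Gamma_c(U\times_TU,\Psi\boxtimes\Psi^{-1}).
\end{gather*}
Let $\mc D_{<d}$ be the thick subcategory generated by the $R\Gamma_c(Y)$ with $\dim Y<d$. It has no nonzero maps to $\one(-d)$.

Write a point of $U\times_TU$ as $((u_i),(v_iu_i))$ with $\prod v_i=1$, and stratify by the set $I=\{i:v_i=1\}$. For $i\notin I$ put $w_i=(1-v_iu_i)/(1-u_i)$. For fixed $v_i$ this is a coordinate ranging over $\Gm-\{1,v_i\}$, and the $i$-th factor of $\Psi\boxtimes\Psi^{-1}$ is $\alpha_i^{-1}(v_i)\otimes(\alpha_i\beta)(w_i)$. As $\alpha_i\beta\ne 1$, its compactly supported direct image along $w_i$ comes only from the two removed points, so it is a shifted sum of Kummer motives. Thus every stratum other than the diagonal contributes $R\Gamma_c$ of Kummer motives on a variety of dimension $|I|+(r-|I|-1)=r-1$. Hence the cone of $Q^{\otimes n}\to R\Gamma_c(U^n)$ lies in $\mc D_{<rn}$, and $\End(\mc K)=\CH_{rn}(U^n)_E=E$.

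Now $\End(\pi_*\mc K)=\Hom(\pi^*\pi_*\mc K,\mc K)$, and $T^n\times_{T^{(n)}}T^n$ is the union of the graphs of the permutations. Restriction to these graphs gives a map $\pi^*\pi_*\mc K\to\bigoplus_\sigma\sigma^*\mc K$. Stratifying by the set of graphs through a point shows that its cone is an iterated extension of objects $b_!a^*\mc K$. So the cone has weights $\le0$. Since $\mc K$ has weight zero, $\bigoplus_\sigma\Hom(\sigma^*\mc K,\mc K)$ surjects onto $\End(\pi_*\mc K)$. By the first step, each summand is spanned by the corresponding permutation.
\end{proof}

\subsection{A monoid of matrices}
Let $z^r=t$, and view $k(z)$ as a $K$-vector space of dimension $r$. A linear endomorphism $\gamma$ is given by $\gamma(z^i)=z^iP_i(z)$, for rational functions $P_i$ indexed by $\Z/r$. Call $\gamma$ \textbf{admissible of degree $n$} if each $P_i$ has order $0$ at $z=0$, has order $-n$ at $z=\infty$, is regular along $z^r=1$, and satisfies $P_i(1)=1$. The last condition says that $\gamma$ preserves evaluation at $z=1$. We use the same terms in families. Let $x_i(\gamma)=P_i(0)$, and let $y_i(\gamma)$ be the leading coefficient of $P_i$ at infinity. Products of admissible elements are admissible, and
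\begin{gather}\label{eqxy}
x_i(\gamma\gamma')=x_i(\gamma)x_i(\gamma'),\qquad y_i(\gamma\gamma')=y_{i+\deg\gamma'}(\gamma)\,y_i(\gamma').
\end{gather}
So the Kummer motive $\Psi=\bigotimes_i\alpha_i(x_i)\otimes\beta(y_i)$ is multiplicative.

Let $W_n$ be the variety of admissible elements of degree $n$ for which the $P_i$ are polynomials. It is open in $\A^{rn}$. For $\gamma\in W_n$, the determinant is a polynomial in $t$ of degree $n$, with constant term $\prod x_i$ and leading coefficient $\pm\prod y_i$. Its zeros define a map $\delta:W_n\to T^{(n)}$. Writing $P_i=a_i+(1-a_i)z$ identifies $(W_1,\delta,\Psi)$ with $(U,f,\Psi)$. Up to normalization, the elements of $W_1$ are the whirls of Lam--Pylyavskyy \cite{LP}.

\begin{thm}\label{thmFd}
Work over $\ol k$. Let $\Sigma\subset T$ be finite, let $S=T-\Sigma$, and let $\chi=\bigotimes_{s\in\Sigma}\chi_s(s-t)$ for arbitrary characters $\chi_s$. Then $H=R\Gamma_c(S,\mc H\otimes\chi)[r]$ is even.
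\end{thm}
\begin{proof}
By proposition \ref{propKatz} and the Euler characteristic formula, the realization of $H$ lies in degree zero. Its dimension $d$ is $r|\Sigma|+1$ if $1\notin\Sigma$, and $r|\Sigma|$ if $1\in\Sigma$. Put $n=d+1$.

The product map $\mu:U^n\to W_n$ satisfies $\delta\mu=\pi f^n$ and $\mu^*\Psi=\Psi^{\boxtimes n}$. Its source and target are smooth of the same dimension, so $\mu^!\Psi\cong\mu^*\Psi$. Using lemma \ref{lemClean}, we obtain an endomorphism
\begin{gather*}
\theta:\ \pi_*\mc H^{\boxtimes n}=\delta_!\mu_!\mu^!\Psi\to\delta_!\Psi\to\delta_*\Psi\to\delta_*\mu_*\mu^*\Psi=\pi_*\mc H^{\boxtimes n}.
\end{gather*}
We claim that $\theta\ne0$. Suppose that $\gamma=\gamma_1\cdots\gamma_n$, with the points $t_j=f(\gamma_j)$ distinct. Then $\gamma$ and $\gamma_1$ have the same cokernel at $t_1$. A linear form $w$ defining this cokernel satisfies $u_i(\gamma_1)=w(z^{i+1})/w(z^i)$. So $\gamma$ and $t_1$ determine $\gamma_1$, and we can continue inductively. This works over any ring. Hence, over the locus of distinct points, $U^n\to W_n\times_{T^{(n)}}T^n$ is a monomorphism of smooth varieties of equal dimension, that is, an open immersion. On that locus $\pi^*\theta$ is a matrix indexed by $S_n$, and its entry at $(1,1)$ is therefore the isomorphism $f^n_!\Psi^{\boxtimes n}\to f^n_*\Psi^{\boxtimes n}$. This proves the claim.

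By lemma \ref{lemEnd}, $\theta$ is given by a nonzero element of $E[S_n]$. The motive $\chi^{\boxtimes n}$ descends to a Kummer motive $\chi^{(n)}$ on $S^{(n)}$. Applying $R\Gamma_c(S^{(n)},-\otimes\chi^{(n)})$, we find a nonzero $\xi\in E[S_n]$ whose action on $H^{\otimes n}$ factors through a shift of
\begin{gather}\label{eqGJ}
R\Gamma_c(\delta^{-1}S^{(n)},\Psi\otimes\delta^*\chi^{(n)}).
\end{gather}
By the choice of $n$ and the Chinese remainder theorem, a polynomial $P$ of degree $\le n$ is freely and uniquely determined by the following data: its constant and top coefficients, its residues modulo $z^r-s$ for $s\in\Sigma$, and, if $1\notin\Sigma$, the value $P(1)$. Thus
\begin{gather*}
\gamma\mapsto\big((x_i),(y_i),(\gamma|_{t=s})_{s\in \Sigma}\big)
\end{gather*}
identifies $\delta^{-1}S^{(n)}$ with $\Gm^r\times\Gm^r\times\prod_sG_s$. Here $G_s=\GL_r$ for $s\ne1$, and $G_1$ is the stabilizer of a nonzero linear form. The coefficient in \eqref{eqGJ} is the product of the $\alpha_i(x_i)$, the $(\beta\prod_s\chi_s^{-1})(y_i)$, and the $\chi_s(\det)$. These characters are not all trivial, since $\alpha_i\beta\neq 1$, and each $\det:G_s\to\Gm$ has a section. So \eqref{eqGJ} vanishes by lemma \ref{lemTorus}, and $\xi$ kills $H^{\otimes n}$.

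In particular $\xi$ kills $(E^d)^{\otimes(d+1)}$. By Schur--Weyl duality it is a multiple of the antisymmetrizer, so $\bigwedge^{d+1}H=0$.
\end{proof}

\begin{cor}\label{corStalk}
Let $r\ge3$, and let $s$ be a closed point of $T$. Then $R\Gamma(s,\mc H|_s)$ is $F$-finite, with eigenvalues of absolute value at most $q^{(r-1)/2}$.
\end{cor}
\begin{proof}
Over $\ol k$, eliminate $u_r$ from the equation $f=s$. This exhibits $\mc H|_s[r-1]$ as the motive of theorem \ref{thmFd} for the characters $(\alpha_1\beta,\dots,\alpha_{r-1}\beta;1)$, with $\Sigma=\{s\}$ and $\chi_s=(\alpha_r\beta)^{-1}$. So it is even. The bound is Deligne's bound for $H^{r-1}_c$ \cite[Th\'eor\`eme 3.3.1]{Del}.
\end{proof}

\subsection{Symplectic motives and their twists}\label{ssecSymp}
In this subsection and in sections \ref{secSpin} and \ref{secBB} we assume that
\begin{gather}\label{eqS}
r=2h\ge4,\qquad\beta=1,\qquad\alpha_{i+h}=\alpha_i^{-1},\qquad\alpha_i^2\ne1 .
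\end{gather}
The involution $\#$ of $U$ which shifts indices by $h$ satisfies $\#^*\Psi=\Psi^{-1}$. With Poincar\'e duality it gives a pairing on $\rho$. The pairing is alternating, because $\rho$ is irreducible and a single unipotent block of even size preserves no nondegenerate symmetric form.

Let $g\in k[t]$ be squarefree of even degree $m$, with $g(0)g(1)\ne0$. Put $\rho_g=\rho\otimes\phi(g)$, and let $j_*\rho_g$ be its middle extension to $\PP^1$. In the coordinates $v_i=1/u_i$, the motive $\Psi\otimes\phi(g\circ f)$ extends to a Kummer motive
\begin{gather*}
\Psi_g=\bigotimes_i\alpha_i^{-1}(1-v_i)\otimes\phi(g^*(v_1\cdots v_r))\quad\text{on}\quad U_g=\{v\in\A^r: v_i\ne1,\ g^*(v_1\cdots v_r)\ne0\},
\end{gather*}
where $g^*(t)=t^mg(1/t)$. For a nonempty open $S\subset T-\{g=0\}$, define
\begin{gather*}
H_g=R\Gamma_c(U_g,\Psi_g)(h)[r],\qquad H_{g,S}=R\Gamma_c(U_S,\Psi_g)(h)[r].
\end{gather*}

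\begin{prop}\label{propPure}
The map $R\Gamma_c(U_g,\Psi_g)\to R\Gamma(U_g,\Psi_g)$ is an isomorphism, so $\#$ makes $H_g$ self-dual. The motive $H_{g,S}$ is even, and $\bigoplus_{|\lambda|=1}(H_{g,S})_\lambda$ maps isomorphically to $H_g$. The realization of $H_g$ is the quadratic space
\begin{gather*}
V_g=H^1(\PP^1_{\ol k},j_*\rho_g)(h),
\end{gather*}
which has dimension $mr$.
\end{prop}
\begin{proof}
Take the closure of the graph of $f$ on $U_g$ in $(\PP^1)^r\times\PP^1$. In the chart where all $u_i$ are finite, and in the chart where all $v_i$ are finite, the boundary has normal crossings because $g(1)\ne0$. All its components there have nontrivial monodromy. At the remaining points the argument of lemma \ref{lemClean} applies, as the twist depends only on $f$. This proves the first claim.

The motive $H_{g,S}$ is even by theorem \ref{thmFd}, and its eigenvalues satisfy $|\lambda|\le1$ by \cite{Del}. The complement $U_g-U_S$ consists of finitely many fibers of $f$ over $T$, together with the locus $\prod v_i=0$. The latter is stratified by powers of $\Gm-\{1\}$, and $R\Gamma_c(\Gm-\{1\},\alpha_i^{-1}(1-v))=\one[-1]$. With corollary \ref{corStalk}, this shows that the cone of $H_{g,S}\to H_g$ is $F$-finite with eigenvalues $|\lambda|<1$. So $H_g$ is $F$-finite with eigenvalues $|\lambda|\le1$, and self-duality forces $|\lambda|=1$. This gives the second claim.

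Finally, $V_g$ is the weight zero part of $H^1_c(S_{\ol k},\rho_g)(h)$ by \cite[1.8.1 and 3.2.3]{Del}. The codimensions of the inertia invariants at the roots of $g$ and at $0,1,\infty$ add up to $mr+r+1+(r-1)$. Subtracting $2r$ gives the dimension.
\end{proof}

\section{Hecke modifications}\label{secHecke}
In this section we work over $\ol k$ with $\ell$-adic sheaves, and we ignore Tate twists. The characters are subject only to $\alpha_i\beta\ne1$. The results are essentially those of \cite{KY}, and the arguments follow \cite{HNY}. We include proofs in order to have them in our coordinates.

Let $\Lambda_0=\ol k[z^{\pm1}]$, viewed as a lattice of rank $r$ over $\ol k[t^{\pm1}]$. Let $\Gr_n\to(T^\circ)^n$ be the Beilinson--Drinfeld Grassmannian of lattices which agree with $\Lambda_0$ away from $n$ given points. Let $\Gamma$ be the group of admissible elements that are invertible at $t=1$. Let $\Gamma_n\to(T^\circ)^n$ parametrize those $\gamma\in \Gamma$ which are automorphisms of $\Lambda_0$ away from the $n$ points. A lattice is \textbf{generic} if it has the form $\gamma\Lambda_0$ with $\gamma\in\Gamma$.

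\begin{lem}\label{lemGeneric}
The map $\gamma\mapsto\gamma\Lambda_0$ is an open immersion $\Gamma_n\to\Gr_n$. A lattice which is not generic is fixed by a cocharacter $\lambda:\Gm\to\Gamma$ with $\lambda^*\Psi$ nontrivial.
\end{lem}
\begin{proof}
A lattice is a vector bundle on $T$. It carries the filtrations by order at $z=0$ and $z=\infty$, the second of which we shift by the degree of the lattice. It also carries the linear form at $t=1$ given by evaluation at $z=1$. It is generic exactly when it is isomorphic to $\Lambda_0$ with this structure. The sheaf of infinitesimal automorphisms of $\Lambda_0$ consists of the maps $z^i\mapsto z^iQ_i$ with $Q_i(1)=0$. This is the direct image of $\mc O(-1)^r$ from the projective $z$-line, and it has no cohomology. So $\Lambda_0$ is an open point of the moduli stack, and its automorphism group is $W_0=\{1\}$. This gives the first claim.

By the Birkhoff decomposition, any lattice has a basis $e_0,\dots,e_{r-1}$ adapted to both filtrations. That is, putting $e_{i+r}=te_i$, the function $e_i$ has order $i$ at $0$ and order $-w(i)$ at $\infty$, for a permutation $w$ of $\Z$. Suppose that $i<j$ and $w(i)>w(j)$. Then we may add any multiple of $e_j$ to $e_i$, and so arrange that $e_i(1)=0$ or $e_j(1)=0$. If there is no such pair then $w$ is a translation, and the lattice is generic unless some $e_i(1)$ vanishes. So for a non-generic lattice we may assume that $e_i(1)=0$ for some $i$. Scaling this one basis vector is a cocharacter of $\Gamma$, and it pulls $\Psi$ back to $\alpha_i\beta$.
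\end{proof}

For a representation $A$ of $\GL_r^n$, let $\mc S_A$ be the sheaf on $\Gr_n$ given by the geometric Satake equivalence \cite{MV}, normalized to be perverse on the fibers. Let $\mc E(A)$ be the compactly supported direct image of $\mc S_A|_{\Gamma_n}\otimes\Psi$ to $(T^\circ)^n$. Our convention is that the standard representation $\mathrm{St}$ corresponds to sublattices of colength one, so $\mc E(\mathrm{St})=\rho$.

Over distinct points, $\mc S_{\mathrm{St}^{\boxtimes n}}$ is a shifted constant sheaf on a variety of sublattices which does not depend on the order of the points. This makes $\mc E(\mathrm{St}^{\boxtimes n})$ equivariant for $S_n$. On the small diagonal, the action is induced by permuting the factors of $\mathrm{St}^{\otimes n}$.

\begin{prop}\label{propEigen}
Multiplication in $\Gamma$ induces isomorphisms
\begin{gather*}
\mc E(A_1)\boxtimes\dots\boxtimes\mc E(A_n)\cong\mc E(A_1\boxtimes\dots\boxtimes A_n).
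\end{gather*}
When every $A_j$ is $\mathrm{St}$, the above action of $S_n$ becomes the usual action on $\rho^{\boxtimes n}$. Thus $\mc E$ is a monoidal functor on representations of $\GL_r$, and it respects the exterior powers of $\mathrm{St}$ and of its dual.
\end{prop}
\begin{proof}
The right side is computed on the space of chains of modifications $\Lambda_0,\Lambda_1,\dots,\Lambda_n$ with $\Lambda_n$ generic. The left side is computed on the open subset where every $\Lambda_j$ is generic. Stratify the complement by the first non-generic lattice $\Lambda_j$, and fix $\Lambda_1,\dots,\Lambda_j$ and the $n$ points. The cocharacter of lemma \ref{lemGeneric} acts on the rest of the chain. By lemma \ref{lemTorus}, the complement contributes nothing.

Since $\rho\boxtimes\rho$ is irreducible, a transposition acts by $\pm1$ times the usual symmetry. If the sign were $-1$, restriction to the small diagonal would give $\mc E(\bigwedge^{r+1}\mathrm{St})=\Sym^{r+1}\rho$. This is impossible, as the left side is zero.
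\end{proof}

\section{The spinor module}\label{secSpin}
We return to the setting of subsection \ref{ssecSymp}, with $m\ge2$. Write $\langle\ ,\ \rangle$ for the form on $V_g$, and $\{\ ,\ \}$ for the anticommutator.

\begin{thm}\label{thmSpin}
There exist a motive $N\in\DM(k)$, morphisms $e:H_g\otimes N\to N$ and $\omega:N\to N$ over $\ol k$, and a sign $\epsilon$, with the following properties on the realization $\mathbb N$ of $N$.
\begin{enumerate}[(i)]
\item The graded vector space $\mathbb N$ has Euler characteristic $\pm2^{mh}$.
\item For $a,b\in V_g$, we have $\{e(a),e(b)\}=\langle a,b\rangle$ and $Fe(a)=\epsilon\, e(Fa)F$.
\item The operator $\omega$ is invertible and anticommutes with every $e(a)$.
\end{enumerate}
\end{thm}

Multiplying $g$ by a constant changes Frobenius on $H_g$ only by a sign, so we assume that $g(1)=1$. Let $c_g$ be the leading coefficient of $g$. We will use the characters $(\alpha_i\phi;\phi)$ and the associated objects $\Psi'$, $\rho'$ and $\mc E'$. On $U$ we have $\Psi'=\Psi\otimes\phi(f)$, so $\rho'=\rho\otimes\phi(t)$.

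\subsection{Square roots}
Regard $z^h$ as the operator of multiplication by $z^h$, and define
\begin{gather*}
\mc J=\{J=z^h\gamma:\ \gamma\in W_{mh},\ J^2=t\,g(t)\}.
\end{gather*}
Put $x_i(J)=x_i(\gamma)$ and $y_i(J)=y_i(\gamma)$. Since $r$ divides $mh$, we have $x_ix_{i+h}=g(0)$ and $y_iy_{i+h}=c_g$ on $\mc J$. Let
\begin{gather*}
\mc L=\bigotimes_{i=1}^h(\alpha_i\phi)(x_i)\otimes\phi(y_i),\qquad N=R\Gamma_c(\mc J,\mc L).
\end{gather*}
Each $J$ makes $\Lambda_0$ a torsion-free module on the smooth curve $w^2=tg(t)$ over $T$. This module is locally free of rank $h$, and the same holds in families. In particular $J$ has rank $h$ at each root of $g$.

\begin{lem}\label{lemEuler}
The Euler characteristic of $\mathbb N$ is $\pm2^{mh}$.
\end{lem}
\begin{proof}
Work over $\ol k$, and let $s_1,\dots,s_m$ be the roots of $g$. Let $\mc Q$ be the variety of $\gamma\in\Gamma$ such that $\Lambda_0/\gamma\Lambda_0$ is a sum of $h$ copies of the residue field at each $s_l$. The map $\vartheta(\gamma)=z^{-h}\gamma^{-1}z^h$ is an anti-automorphism of $\Gamma$ which preserves $\Psi'$. The map $\theta(\gamma)=g\cdot\vartheta(\gamma)$ is an involution of $\mc Q$, and $\theta(\gamma)=\gamma$ if and only if $(z^h\gamma)^2=tg$. So its fixed locus is $\mc J$.

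For an automorphism of finite order prime to $q$, the alternating trace on compactly supported cohomology is the Euler characteristic of the fixed locus \cite[Theorem 3.2]{DL}. Applied to a Kummer cover of $\mc J$, this gives $\chi(\mathbb N)=\chi(\mc J)$. On $\mc Q$, the sheaf $\Psi'$ comes from a Kummer cover that extracts a root of a monomial in the $\theta$-invariant functions $x_i/x_{i+h}$ and $y_i/y_{i+h}$. Lift $\theta$ to this cover so that it fixes the root. The other lifts have no fixed points, so
\begin{gather}\label{eqLef}
\chi(\mathbb N)=\chi(\mc J)=\sum_i(-1)^i\operatorname{tr}\big(\theta\mid H^i_c(\mc Q,\Psi')\big).
\end{gather}

The variety $\mc Q$ is the generic part of the product of Grassmannians that supports $\mc S_{(\bigwedge^h\mathrm{St})^{\boxtimes m}}$ over $(s_1,\dots,s_m)$. By proposition \ref{propEigen}, its cohomology lies in one degree and equals $\bigotimes_l\bigwedge^h\rho'_{s_l}$. Let $\gamma=\gamma_1\cdots\gamma_m$ with $\gamma_l$ supported at $s_l$. Then $\theta(\gamma)=\theta_m(\gamma_m)\cdots\theta_1(\gamma_1)$, where
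\begin{gather*}
\theta_l=\frac{t-s_l}{1-s_l}\cdot\vartheta .
\end{gather*}
The identification of proposition \ref{propEigen} does not depend on the order of the points. So up to a scalar, $\theta$ acts as $\bigotimes_l\theta_l$.

On modifications of length one, $\vartheta$ induces an isomorphism $b:\rho'\to\mc E'(\mathrm{St}^\vee)=\rho'^\vee$. By irreducibility $b$ is a multiple of the symplectic form. The projection $\mathrm{St}^{\otimes h}\to\bigwedge^h\mathrm{St}$ corresponds to integration over the complete flags between two lattices, and likewise for $\mathrm{St}^\vee$. Since $\vartheta$ takes a chain to the reversed chain, it induces a multiple of $\bigwedge^hb$ on $\bigwedge^h\rho'$. Multiplication by the scalar $(t-s_l)/(1-s_l)$ corresponds to the isomorphism $\bigwedge^h\mathrm{St}^\vee\otimes\det\cong\bigwedge^h\mathrm{St}$. Hence $\theta_l$ is a multiple of the symplectic star operator on $\bigwedge^h\rho'_{s_l}$.

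Write $\rho'_{s_l}$ as an orthogonal sum of planes $\Pi_1,\dots,\Pi_h$. The star operator takes $\bigotimes_i\bigwedge^{d_i}\Pi_i$ to $\bigotimes_i\bigwedge^{2-d_i}\Pi_i$. It preserves only the summand $\bigotimes_i\Pi_i$, of dimension $2^h$, and it is a scalar there. So the trace of $\theta$ comes from one subspace of dimension $2^{mh}$ on which $\theta$ is a scalar. The scalar is $\pm1$ because $\theta^2=1$. We conclude by \eqref{eqLef}.
\end{proof}

\subsection{Clifford multiplication}
Let $S=T^\circ-\{g=0\}$, and let $C\to S$ be the geometrically connected \'etale double cover $w^2=tg(t)$. Put
\begin{gather*}
H'=R\Gamma_c(U_C,\Psi')(h)[r]=H'_+\oplus H'_-,
\end{gather*}
where the summands are the eigenspaces of the covering involution $\sigma$. Then $H'_-=H_{g,S}$, which contains $H_g$ as a summand by proposition \ref{propPure}. The realization $V'=V'_+\oplus V'_-$ is $H^1_c(C_{\ol k},\rho')(h)$. It carries the symmetric form $\int_{U_C}a\cup\#^*b$, for which $V'_+$ and $V'_-$ are orthogonal. We scale this form so that it extends $\langle\ ,\ \rangle$.

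Let $J\in\mc J$ and $\gamma\in\Gamma$. If the lattice $\gamma\Lambda_0$ is stable under $J$, then $J^\gamma=\gamma^{-1}J\gamma$ lies in $\mc J$. As in \eqref{eqxy}, we find
\begin{gather*}
x_i(J^\gamma)=x_i(J)\frac{x_i(\gamma)}{x_{i+h}(\gamma)},\qquad y_i(J^\gamma)=y_{i+\deg\gamma}(J)\frac{y_i(\gamma)}{y_{i+h}(\gamma)} .
\end{gather*}
Using \eqref{eqS} and $y_iy_{i+h}=c_g$, we deduce an isomorphism
\begin{gather}\label{eqCocycle}
\mc L(J^\gamma)\cong\mc L(J)\otimes\Psi'(\gamma)\otimes\phi(c_g)^{\deg\gamma}.
\end{gather}
In each degree it is pulled back from a connected torus of coordinates. It is therefore compatible with products in $\Gamma$, up to scalars that depend only on the degrees.

Let $Z\subset\mc J\times U_C$ be the closed subscheme of triples $(J,\gamma,x)$, with $x\in C$ over $f(\gamma)$, such that $\gamma\Lambda_0\subset\Lambda_0$ is a submodule for $J$ with cokernel at $x$. Let $p,p':Z\to\mc J$ send a triple to $J$ and to $J^\gamma$. Apply lemma \ref{lemGeneric} to $\gamma\Lambda_0$ and to $\gamma^{-1}\Lambda_0$. It shows that through either map, $Z$ is open in a $\PP^{h-1}$-bundle over $\mc J\times C$. So $p$ and $p'$ are smooth of relative dimension $h$. The map $(J,\gamma,x)\mapsto(J^\gamma,\gamma,x)$ is a second closed immersion of $Z$ into $\mc J\times U_C$.

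Restriction to $Z$, followed by \eqref{eqCocycle} and the trace along $p'$, defines a morphism
\begin{gather*}
c:H'\otimes N\to N .
\end{gather*}
Exchanging $p$ and $p'$, and using $\#$ to pass from $\Psi'$ to $\Psi'^{-1}$, defines a second morphism $c':H'\otimes N\to N$. Thus $c$ passes to a smaller lattice and $c'$ to a larger one. Both are defined over $k$ after twisting $H'$ by the constant character $\phi(c_g)$. So both satisfy the Frobenius relation of theorem \ref{thmSpin}(ii), with $\epsilon=\phi(c_g)$.

\begin{lem}\label{lemRelations}
There are $\kappa_\pm,\kappa'_\pm\in\End(\mathbb N)$ and $\tau\in E^\times$ such that for $a\in V'_\pm$ and $b\in V'$,
\begin{gather*}
\{c(a),c(b)\}=\langle a,b\rangle\kappa_\pm,\qquad\{c'(a),c'(b)\}=\langle a,b\rangle\kappa'_\pm,\qquad\{c(a),c'(b)\}=\tau\langle a,b\rangle .
\end{gather*}
\end{lem}
\begin{proof}
We first describe a composite of two of the operators. For signs $\epsilon_1,\epsilon_2$, let $Y_{\epsilon_1\epsilon_2}\to C^2$ parametrize chains $\Lambda_0,\Lambda_1,\Lambda_2$ with $\Lambda_2=\gamma\Lambda_0$ generic. Here the $j$-th step has length one, is supported at the image in $S$ of the $j$-th point, and goes down or up according as $\epsilon_j$ is $-$ or $+$. The locus where $\Lambda_1$ is generic is $U_C^2$. By the proof of proposition \ref{propEigen}, $\Psi'(\gamma)$ has the same compactly supported direct image to $C^2$ from $U_C^2$ as from $Y_{\epsilon_1\epsilon_2}$.

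Let $Z_{\epsilon_1\epsilon_2}\subset\mc J\times Y_{\epsilon_1\epsilon_2}$ be the closed subscheme where both steps are modifications of modules for $J$, at the given points of $C$. The map $J^\gamma:Z_{\epsilon_1\epsilon_2}\to\mc J$ is smooth of relative dimension $r$. Restriction and trace commute with extension by zero. So the composite operator is restriction to $Z_{\epsilon_1\epsilon_2}$, followed by the trace along $J^\gamma$.

\emph{Equal signs.} Away from $C\times_SC\subset C^2$, the two steps can be taken in either order. This gives an involution of $Y_{--}$ there, which preserves $\gamma$ and $Z_{--}$. By proposition \ref{propEigen} it acts on $\rho'\boxtimes\rho'$ by the usual symmetry. On $H^2_c(C^2,\rho'\boxtimes\rho')=V'\otimes V'$, that symmetry is $a\otimes b\mapsto-b\otimes a$. So the map $a\otimes b\mapsto\{c(a),c(b)\}$ kills all classes compactly supported off $C\times_SC$. It therefore factors through $H^2_c(C\times_SC,\rho'\otimes\rho')$. This space has dimension two, with coordinates $\langle a,b\rangle$ and $\langle\sigma a,b\rangle$. The first relation follows. The second is obtained in the same way after inverting $\gamma$.

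\emph{Opposite signs.} Exchange the two points for $Y_{+-}$, and forget $\Lambda_1$. Then $Y_{-+}$ and $Y_{+-}$ map properly onto the same variety $Y$. Both maps are isomorphisms away from the locus $\gamma=1$, where the fibers are $\PP^{r-1}$. Near that locus $\Lambda_2=(1+B/(t-t_0))\Lambda_0$, where $t_0$ is the point at which the lattice goes up and $B$ is a matrix of rank at most one. So $Y$ is \'etale locally the product of a curve with the cone of such matrices, and $Y_{-+}$, $Y_{+-}$ are its two small resolutions. The fiber product $\widehat Y=Y_{-+}\times_YY_{+-}$ induces an isomorphism between the two direct images of the constant sheaf, since both are the intersection complex. On $\rho'\boxtimes\rho'^\vee$ this isomorphism is a nonzero scalar, by irreducibility.

The subschemes $Z_{-+}$ and $Z_{+-}$ have the same image in $\mc J\times Y$. The preimage of this image in $\mc J\times Y_{+-}$ is $Z_{+-}\cup(\mc J\times D)$, where $D$ is the $\PP^{r-1}$-bundle $\gamma=1$ over the diagonal of $C^2$. Both pieces have relative dimension $r$ over $\mc J$ through $J^\gamma$, and the same holds for the other resolution. So our traces are determined by their effect on the top cohomology of the fibers. To compare them, we may fix $J^\gamma$ and compare Borel--Moore classes in degree $2r$. We claim that $\widehat Y$ takes
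\begin{gather}\label{eqFlop}
[Z_{-+}]\quad\text{to}\quad[Z_{+-}]+(-1)^{h-1}[D].
\end{gather}
Only the coefficient of $D$ is in question, and it is local on $C$. Split $\Lambda_0$ locally into the two eigenbundles of $J^\gamma$. Then the image of $Z_{-+}$ consists of the matrices $B$ in one diagonal block of size $h$. In the cone direction, $\widehat Y$ is the total space of $\mc O(-1,-1)$ on $\PP^{r-1}\times\PP^{r-1}$. Let $\xi_1,\xi_2$ be the hyperplane classes, the first coming from $Y_{-+}$, and let $\lambda$ be the equation of the zero section. The subscheme $Z_{-+}$ is cut out by $2h$ equations. On $\widehat Y$ they become $h$ coordinates of the first factor, together with the products of $\lambda$ with $h$ coordinates of the second. The divisor of $\lambda$ restricts to $-\xi_1-\xi_2$ on the zero section. So the pullback of $[Z_{-+}]$ is its strict transform plus the class
\begin{gather*}
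\xi_1^h\sum_{i+j=h-1}(-\xi_1)^i\xi_2^j
\end{gather*}
on the zero section. The coefficient of $\xi_1^{r-1}$ is $(-1)^{h-1}$, which proves \eqref{eqFlop}.

On $D$ we have $J^\gamma=J$, and $D\cap U_C^2$ is the diagonal. So $D$ contributes a nonzero multiple of $\langle a,b\rangle$. We have shown that
\begin{gather*}
c'(b)c(a)=\mu\,c(a)c'(b)+\tau\langle a,b\rangle
\end{gather*}
for some constants $\mu,\tau\in E^\times$. To find $\mu$, choose $a,b\in V_g$ with $\langle a,a\rangle=0$ and $\langle a,b\rangle=1$. Then $c(a)\ne0$ by the last formula, and $c(a)^2=0$ by the first relation. Hence $0=c'(b)c(a)^2=\tau(1+\mu)c(a)$, and $\mu=-1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmSpin}]
Claim (i) is lemma \ref{lemEuler}. Next we construct a morphism $a_0:\one\to H'_+$ with $\langle a_0,a_0\rangle\ne0$. We have $R\Gamma_c(U,\Psi')=\bigotimes_iB_i$, where $B_i$ is the cohomology of the $i$-th factor. That factor has nontrivial monodromy at all three punctures, by \eqref{eqS}. So $B_i$ has one-dimensional realization, and $B_{i+h}\cong B_i^\vee(-1)[-2]$. Coevaluation gives a map $\one\to R\Gamma_c(U,\Psi')(h)[r]$. It spans the realization, on which the form is nondegenerate. By corollary \ref{corStalk} and \eqref{eqEigen}, the obstruction to lifting this map to $H'_+=R\Gamma_c(U_S,\Psi')(h)[r]$ vanishes. Let $a_0$ be a lift.

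Thus each of $V'_\pm$ contains a non-isotropic vector $a$, and $\kappa_\pm$ is a multiple of $c(a)^2$. By the third relation of lemma \ref{lemRelations}, $\kappa_\pm$ commutes with every $c'(b)$, and hence with $\kappa'_\pm$. For $\lambda\in E$, put $e_0=c+\lambda c'$. Then for $a\in V'_\pm$,
\begin{gather*}
\{e_0(a),e_0(b)\}=\langle a,b\rangle R_\pm,\qquad R_\pm=\kappa_\pm+2\lambda\tau+\lambda^2\kappa'_\pm .
\end{gather*}
The eigenvalues of $R_\pm$ are nonzero polynomials in $\lambda$, so we can choose $\lambda$ with both $R_\pm$ invertible. Being multiples of squares $e_0(a)^2$, the operators $R_\pm$ commute with every $e_0(b)$. They also commute with $F$, which preserves the form.

For dual bases $(a_i)$, $(a_i^\vee)$ of $V_g$, the tensor $\sum a_i\otimes a_i^\vee$ realizes the coevaluation of the self-dual motive $H_g$. Since $R_-$ is a multiple of $\sum e_0(a_i)e_0(a_i^\vee)$, it comes from an endomorphism of $N_{\ol k}$. Choose an inverse square root of $R_-$ which is a polynomial in $R_-$. Then $e=R_-^{-1/2}e_0|_{H_g}$ and $\omega=e_0(a_0)$ satisfy (ii) and (iii).
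\end{proof}

\section{The Beilinson--Bloch conjecture}\label{secBB}

\subsection{Hypergeometric motives}
We keep the assumptions of subsection \ref{ssecSymp}. Write $V=V_g$, let $V_\lambda$ be the generalized eigenspaces of $F$, and put $\nu=\dim V_1$. Call a vector of $V$ \textbf{algebraic} if it comes from $\Hom(\one,H_g)$.

\begin{prop}\label{propCycle}
The rank of the form $\langle\ ,\ \rangle$ on the algebraic vectors is not $\nu-1$.
\end{prop}
\begin{proof}
Suppose that it is. Then $m\geq 2$, and $V_1$ has an orthogonal basis $b_1,\dots,b_{\nu-1},v$ with the $b_i$ algebraic. The vector $v$ is non-isotropic and fixed by $F$. We will reach a contradiction by showing that $v$ is algebraic. Take $N,e,\omega,\epsilon$ from theorem \ref{thmSpin}, and let $\mc A\subset\End(\mathbb N)$ be the image of $\End(N_{\ol k})$.

Choose one member of each pair $\{\lambda,\lambda^{-1}\}$ of eigenvalues with $\lambda\ne\pm1$, and let $I$ be the sum of the chosen $V_\lambda$. It is isotropic, and it is dual to the sum $I'$ of the others. Let $(a_i)$ and $(a_i^\vee)$ be dual bases of $I$ and $I'$. The tensor $\sum a_i\otimes a_i^\vee$ comes from a morphism $\one\to H_g\otimes H_g$, since the projector onto $I$ is a polynomial in $F$. So $\sum e(a_i)e(a_i^\vee)$ lies in $\mc A$. By the Clifford relations this operator is diagonalizable, and its kernel $\mathbb N'$ satisfies $\mathbb N\cong\bigwedge^\bullet I\otimes\mathbb N'$, with $I$ in degree zero. Thus the projector onto $\mathbb N'$ lies in $\mc A$. The space $\mathbb N'$ is stable under $F$, $\omega$ and $e(V_1\oplus V_{-1})$. Writing $2d=\dim(V_1\oplus V_{-1})$, we have
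\begin{gather}\label{eqChi}
\chi(\mathbb N')=\pm2^d .
\end{gather}

Put $F'=F\,e(b_1)\cdots e(b_{\nu-1})\,\omega^j\in\mc A$, with $j\in\{0,1\}$ chosen so that $F'$ commutes with $e(v)$. Let $W$ be the orthogonal complement of $v$ in $V_1\oplus V_{-1}$. It is nondegenerate of dimension $2d-1$. Conjugation by $F'$ acts on $e(W)$ with sole eigenvalue $-1$. So $e(W)$ takes the generalized eigenspace $\mathbb N'_\mu$ of $F'$ to $\mathbb N'_{-\mu}$. As $e(W)$ contains invertible operators, $\chi(\mathbb N'_\mu)=\chi(\mathbb N'_{-\mu})$.

The two eigenspaces of $e(v)$ on $\mathbb N'_\mu$ are graded modules over the even Clifford algebra of $W$, which is a matrix algebra of size $2^{d-1}$. Write their Euler characteristics as $2^{d-1}n_\mu^+$ and $2^{d-1}n_\mu^-$. By \eqref{eqChi}, the sum of $n_\mu^++n_\mu^-$ over the pairs $\{\mu,-\mu\}$ is $\pm1$. So $n_\mu^+\ne n_\mu^-$ for some $\mu$. The projector $P\in\mc A$ onto this $\mathbb N'_\mu$ then gives a nonzero alternating trace of $Pe(v)$ on $\mathbb N$.

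Lift $P$ to $\End(N_{\ol k})$, and take the partial trace of $P\circ e$ over $N$. This is a morphism $H_g\to\one$ over $\ol k$ which does not kill $v$. Dualize it, project to $(H_g)_1$, and subtract a combination of the $b_i$. We obtain a morphism $\one\to H_g$ over a finite extension of $k$ whose class is a nonzero multiple of $v$. Since $Fv=v$, its average over the Galois group has the same class. So $v$ is algebraic.
\end{proof}

Let $M_g$ be the generic fiber of $\mc H\otimes\phi(g)$. By lemma \ref{lemClean} it is a Chow motive over $K$. Its realization is $\rho_g$ in the odd degree $r-1$, so all its cycles are homologically trivial. The trace formula gives $L(\rho_g,s)=\det(1-q^{h-s}F\mid V_g)$, whence
\begin{gather*}
\nu=\ord_{s=h}L(\rho_g,s).
\end{gather*}
Cycles on the generic fiber of a Kummer cover of $U_g$ extend by taking closures. With proposition \ref{propPure}, this gives surjections
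\begin{gather}\label{eqSurj}
\Hom(\one,H_g(j-h)[2j-r])=\Hom_{U_g}(\one,\Psi_g(j)[2j])\twoheadrightarrow\CH^j(M_g).
\end{gather}
A class in the kernel vanishes on some $U_S$, and $V_g$ injects into $H^1(S_{\ol k},\rho_g)(h)$. So for $j=h$, the realization map $\Hom(\one,H_g)\to V_g$ factors through $\CH^h(M_g)$. This is the Abel--Jacobi map. Up to normalization, the pullback of $\langle\ ,\ \rangle$ is Beilinson's height pairing \cite{Bei}.

\begin{thm}\label{thmBB}
Assume \eqref{eqS}, and let $g$ be squarefree of even degree with $g(0)g(1)\ne0$.
\begin{enumerate}[(i)]
\item We have $\CH^j(M_g)=0$ for $j\ne h$.
\item Suppose that the height pairing on $\CH^h(M_g)$ has rank at least $\nu-1$, which is automatic if $\nu\le1$. Then $\dim\CH^h(M_g)=\nu$, the Abel--Jacobi map is an isomorphism onto $V_1$, and the height pairing is nondegenerate.
\end{enumerate}
\end{thm}
\begin{proof}
All eigenvalues of $H_g$ have absolute value one, so (i) follows from \eqref{eqEigen} and \eqref{eqSurj}. In (ii), proposition \ref{propCycle} shows that the form has rank $\nu$ on the algebraic vectors. By self-duality, $\one^{\oplus\nu}$ is then a summand of $(H_g)_1$. The complement has zero realization and is a summand of the even motive $H_{g,S}$, so it vanishes. Hence $\Hom(\one,H_g)\to V_1$ is an isomorphism. It factors through the surjection \eqref{eqSurj}, and the claims follow.
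\end{proof}

\subsection{Mirror Dwork varieties}
Let $n$, $q$ and $X$ be as in the introduction, and put $r=n-1$. Let the $\alpha_i$ be the nontrivial characters of order dividing $n$, ordered so that \eqref{eqS} holds. The change of variables below is the one behind the multiplication formula for Gauss sums; compare \cite{OY}.

\begin{prop}\label{propMirror}
The Chow motive of $X$ is the direct sum of $M_1$ and of motives $\one(-i)[-2i]$.
\end{prop}
\begin{proof}
Write the hypersurface \eqref{eqMirror} as
\begin{gather*}
X^\circ=\{x_0+\dots+x_{n-1}=n,\quad t\,x_0\cdots x_{n-1}=1\}.
\end{gather*}
Let $\widetilde X\subset\A^r_K$ be defined by $t\prod_j(1-y_j^n)=1$. Let $\zeta\in k$ be a primitive $n$-th root of unity, and put $x_i=\prod_j(1-\zeta^iy_j)$. A polynomial of degree less than $n$ is determined by its values at the $\zeta^i$, and its constant term is their average. So these formulas identify $X^\circ$ with $\widetilde X/S_r$.

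Decompose the direct image of $\one$ under $y\mapsto(1-y^n)^{-1}$ according to the characters $\alpha$ of $\mu_n$, and call the summands $\mc B_\alpha\in\DM(\Gm)$. Then $R\Gamma_c(X^\circ)$ is the generic fiber of the $r$-th symmetric power of $\bigoplus_\alpha\mc B_\alpha$ for compactly supported convolution on $\Gm$. Expand this power over multisets of characters.

For $\alpha\ne1$, the symmetric square of $\mc B_\alpha$ is the direct image of $\alpha^{\pm1}(1-e_1+e_2)$ along $e_1\in\A^1$, where $e_1,e_2$ are the elementary symmetric functions of two values of $1-y^n$. This is zero. Next, $\mc B_1=\one$, and convolving any motive with $\one$ gives the constant motive on its $R\Gamma_c$. Since $R\Gamma_c(\Gm,\mc B_\alpha)=\one[-1]$ for $\alpha\ne1$, every term containing $\mc B_1$ is mixed Tate. The only term left contains each nontrivial character once, and it is $M_1$.

On each proper face of the Newton polytope, the monomials $x_i$ are part of a basis of the character lattice. So each toric stratum of $X-X^\circ$ is the product of a torus with the complement of a hyperplane arrangement. Thus the cone of $M_1\to R\Gamma_c(X^\circ)\to R\Gamma(X)$ is mixed Tate. This map has a retraction. Indeed, its composite with the projection $R\Gamma(X)\to R\Gamma(X^\circ)\to(f_*\Psi)_K$ is a nonzero multiple of the isomorphism of lemma \ref{lemClean}. The complement of $M_1$ is then mixed Tate of weight zero, hence a sum of motives $\one(-i)[-2i]$.
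\end{proof}

\begin{proof}[Proof of theorem \ref{thmIntro}]
Write $L=K(\sqrt g)$. By proposition \ref{propMirror},
\begin{gather*}
\CH^j(X_L)_0\otimes_\Q E=\CH^j(M_1)\oplus\CH^j(M_g).
\end{gather*}
The only odd cohomology of $X$ is in degree $r-1$, and its $L$-function over $L$ is $L(\rho_1,s)L(\rho_g,s)$. For the polynomial $1$, the space of proposition \ref{propPure} is zero. So $L(\rho_1,s)=1$, and all Chow groups of $M_1$ vanish by theorem \ref{thmBB}. The result now follows from theorem \ref{thmBB} applied to $M_g$.
\end{proof}

\begin{rem}\label{remGriff}
When theorem \ref{thmIntro} applies, no nonzero element of $\CH^h(X_L)_0$ is algebraically trivial over $\ol L$. Such an element has nonzero Abel--Jacobi class. If it were algebraically trivial, then over a finite extension this class would come from a nonzero map from the Tate module of a Jacobian to $\rho(h)$. The map would be surjective, by irreducibility. But inertia acts on a Tate module with Jordan blocks of size at most two, whereas $\rho$ has a block of size $r\ge4$.
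\end{rem}

\subsection{Density of twists}\label{ssecDensity}
\begin{proof}[Proof of corollary \ref{corIntro}]
As $g$ varies, the spaces $V_g$ form an orthogonal lisse sheaf $\mc G$ of rank $mr$, pure of weight zero. We will show that its geometric monodromy group is the full orthogonal group. The argument follows the method of Katz.

Restrict to a line $g=g_0(t)(s-t)$, and let $G$ be the geometric monodromy group there. On this line $\mc G$ is the middle convolution of $\rho\otimes\phi(g_0)$ with $\phi$. By \cite[Section 3.3]{Ka2} it is tame and irreducible. At each finite point, its quotient by the inertia invariants is the corresponding quotient for $\rho\otimes\phi(g_0)$, twisted by $\phi$. The pseudoreflection of $\rho$ at $1$ is unipotent, since $\rho$ is symplectic. So $G$ is topologically generated by:
\begin{enumerate}[(i)]
\item a nontrivial unipotent element at each root of $g_0$;
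\item a reflection at $1$;
\item an element at $0$ which has the eigenvalue $1$ with multiplicity $(m-1)r\ge r$, and every other eigenvalue with multiplicity at most $h$.
\end{enumerate}
The identity component $G^\circ$ is semisimple \cite{Del}, and it is nontrivial by (i). Its isotypic components are permuted transitively by $G$, so they have dimension at least two. Hence the elements (i) and (ii) preserve each of them, and the element (iii) permutes them cyclically. If there were $j\ge2$ components, the eigenvalues of that element would be stable, with their multiplicities, under the $j$-th roots of unity. This contradicts (iii). So $\mc G$ is isotypic, and $G$ preserves a tensor decomposition whose first factor is irreducible under $G^\circ$. A reflection is not a tensor product of two operators on spaces of dimension at least two. Thus $G^\circ$ acts irreducibly.

An irreducible connected semisimple group normalized by a pseudoreflection is special linear, special orthogonal or symplectic \cite[Theorem 1.4]{Ka1}. It follows that $G=O(mr)$. So the geometric and arithmetic monodromy groups of the whole family both equal $O(mr)$.

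By Deligne's equidistribution theorem \cite[Theorem 9.2.6]{KS}, the Frobenius classes become equidistributed in the compact orthogonal group. Since $mr$ is even, outside a closed set of measure zero the multiplicity of the eigenvalue $1$ is zero on the identity component and one on the other component. So the proportions of $g$ with $\nu=0$ and with $\nu=1$ both tend to $1/2$. Theorem \ref{thmIntro} completes the proof.
\end{proof}

\end{document}
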